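# Linear Programming at and near the Cost of Nested Dissection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve linear programs with $m$ variables and treewidth $\tau$ to high accuracy in time $\tilde O(m\tau^{\omega-1})$, the cost of one Cholesky factorization. We solve $n^\alpha$-separable linear programs in time $\tilde O(\min\{m+m^{5\alpha/2},\ m^{1+\alpha}+m^{\alpha\omega}\})$. This breaks the $m^{1/2+2\alpha}$ barrier of Dong, Goranci, Li, Sachdeva and Ye, and it matches nested dissection for $\alpha\le 2/5$ and for $\alpha\ge 4/5$. Planar linear programs take time $\tilde O(m^{5/4})$ instead of $\tilde O(m^{3/2})$.

## 1. Introduction

Consider a feasible linear program
$$\mathrm{OPT}=\min\{c^\top x: Ax=b,\ l\le x\le u\},\qquad A\in\mathbb R^{n\times m},\quad l<u. \tag{1}$$
Its *dual graph* has a vertex for each row and a hyperedge for the support of each column. Let $\omega\in(2,3]$ be any constant such that $k\times k$ matrices can be multiplied in time $O(k^\omega)$. Every $\omega>9/4$ qualifies [O].

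The question is whether (1) can be solved as fast as one linear system with the same structure. Up to logarithmic factors, the best previous bounds are as follows.

- **Dense programs** take time $m^\omega$ (Cohen, Lee and Song [CLS] for the known exponents; Song [S] for every $\omega$).
- **Treewidth $\tau$.** A linear system takes time $m\tau^{\omega-1}$. For linear programs, Dong, Lee and Ye [DLY] obtained $m\tau^2$, and Gu and Song [GS] obtained $m\tau^{(\omega+1)/2}$.
- **Separators of size $n^\alpha$.** Nested dissection solves a linear system in time $m+m^{\alpha\omega}$ [LRT, AY]. For linear programs, Dong, Goranci, Li, Sachdeva and Ye [DGLSY] obtained $m+m^{1/2+2\alpha}$. They call this a natural barrier, because each of $\sqrt m$ iterations applies a dense $m^\alpha\times m^\alpha$ matrix. They pose $m+m^{\alpha\omega}$ as an open problem.

### Results

A *dissection tree* is a rooted binary tree whose leaves are the columns of $A$. Let $h$ be its height, $J_v$ the set of columns below node $v$, and $m_v=|J_v|$.

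For a leaf, $\partial v$ is the support of its column. For an internal node, $\partial v$ is the set of rows with nonzeros both inside and outside $J_v$. The *front* of a node with children $c_1,c_2$ is $\partial c_1\cup\partial c_2$, and the front of a leaf is $\partial v$. Put
$$f_v=\max(1,|\text{front of }v|),\qquad k_v=\min(f_v,m_v).$$
Elimination along the tree costs $O(\sum_v f_vk_v^{\omega-1})$.

We count exact real operations, including square roots, exp, log and random samples. The notation $\tilde O$ hides polynomials in $h$ and $\log(mn)$. In all our applications $h=O(\log m)$.

Let $D=\|u-l\|_2$ and $0<\epsilon\le 1/2$. We say that (1) is *solved in time $\mathcal T$* if a Las Vegas algorithm finds, in expected time $\mathcal T\log(1/\epsilon)$, a point with
$$Ax=b,\qquad l-\epsilon D\le x\le u+\epsilon D,\qquad c^\top x\le \mathrm{OPT}+\epsilon\|c\|_2D. \tag{2}$$
This implies the guarantee of [DGLSY]. If some feasible point has known margin $r$ from the bounds, shrink the box by $\epsilon r/2$ and use accuracy $\epsilon r/(2D)$. The output is then exactly feasible.

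**Theorem 1.** Given a dissection tree, (1) can be solved in time $\tilde O\big(f_{\max}\sum_v k_v^{\omega-1}\big)$, where $f_{\max}=\max_v f_v$.

**Theorem 2.** Given a dissection tree, (1) can be solved in time $\tilde O\big(\sum_v f_vk_v^{\theta-1}\big)$, where $\theta=\max(\omega,5/2)$.

With classical or Strassen multiplication, Theorem 2 matches the cost of elimination on every tree of polylogarithmic height.

Call $A$ *$n^\alpha$-separable*, for $\alpha<1$, if every subhypergraph of its dual graph with $n'$ vertices has a balanced vertex separator of size $O(n'^\alpha)$.

**Corollary 3.**

(a) Given a tree decomposition of the dual graph of width $\tau$, (1) can be solved in time $\tilde O(m\tau^{\omega-1})$.

(b) If $A$ is $n^\alpha$-separable, then once a recursive separator decomposition is known, (1) can be solved in time $\tilde O(\min\{m+m^{5\alpha/2},\ m^{1+\alpha}+m^{\alpha\omega}\})$.

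(c) Minimum-cost $k$-commodity flow on a planar graph with $m$ edges can be solved in time $\tilde O(k^{5/2}m^{5/4})$. The bound in [DGLSY] is $\tilde O(k^{5/2}m^{3/2})$.

As $\omega\to 9/4$, the bounds compare as follows.

| Structure | Previous | This paper | Nested dissection |
|---|---|---|---|
| treewidth $\tau$ | $m\tau^{13/8}$ | $m\tau^{5/4}$ | $m\tau^{5/4}$ |
| $1/4<\alpha\le 2/5$ | $m^{1/2+2\alpha}$ | $m$ | $m$ |
| planar | $m^{3/2}$ | $m^{5/4}$ | $m^{9/8}$ |
| $\alpha=2/3$ | $m^{11/6}$ | $m^{5/3}$ | $m^{3/2}$ |
| $4/5\le\alpha<1$ | $\min(m^{1/2+2\alpha},m^{9/4})$ | $m^{9\alpha/4}$ | $m^{9\alpha/4}$ |

We improve the previous bound for every $\alpha\in(1/4,1)$. For $2/5<\alpha<4/5$ we do not reach nested dissection with the fastest matrix multiplication, so that part of the problem remains open. We do not analyze bit complexity.

### Methods and credit

Theorem 1 builds on Song's idea [S] of freezing the projection during a constant-factor reduction of the gap and solving a fixed-point equation by random coordinate updates. In [S] that step takes quadratic time. With a different potential and an averaging argument, we show that $O(m\log m)$ updates suffice. The sampler follows [DLY, DGLSY].

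Theorem 2 is an interior point method with no global iterations. Each node runs on its own clock. The method follows a weighted path on which large separators move slowly. It draws on:

- the weights of Vaidya [V] and Lee and Sidford [LS], with a damped exponent as in [LS, BLSS];
- the scattering variables of circuit theory [Fe];
- soft maxima and batched low-rank updates [CLS, B].

## 2. Preliminaries

Unmarked norms are Euclidean for vectors and spectral for matrices. At an internal node, the subscript $*$ denotes the stack or direct sum over its two children.

### Nested bases

Let $L$ be the row space of $A$. For internal $v$, let $L_v$ be the restriction of $L$ to $J_v$, and let $L_v^0$ be the span of the rows supported in $J_v$. For a leaf, let $L_v=\mathbb R$ and $L_v^0=0$.

Let $U_v$ be an orthonormal basis of $L_v\ominus L_v^0$, with $d_v$ columns. Then $d_v\le k_v$, the root has $d_v=0$, and we take $U_v=1$ at leaves.

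We have $L_*^0\subseteq L_v^0\subseteq L_v\subseteq L_*$. So there is a matrix $[K_v\ T_v]$ with orthonormal columns such that $U_v=U_*T_v$ and $W_v:=U_*K_v$ spans $L_v^0\ominus L_*^0$. Hence $W=[W_v]_v$ is an orthonormal basis of $L$.

**Lemma 4.** All $K_v,T_v$, and the least-norm solution of a consistent system $Ax=b$, can be computed in time $\tilde O(\sum_v f_vk_v^{\omega-1})$. Moreover, suppose vectors $y_v,g_v\in\mathbb R^{d_v}$ satisfy, at every internal node,
$$y_*\in T_vy_v+\operatorname{range}K_v,\qquad K_v^\top g_*=0,\qquad T_v^\top g_*=g_v. \tag{3}$$
Then their leaf values form vectors $y\in L$ and $g\in L^\perp$.

*Proof.* Work bottom-up, storing $U_v^\top A^\top$, whose nonzero columns are indexed by $\partial v$. Stacking these for the two children gives an $O(k_v)\times f_v$ matrix. Take $K_v$ to be an orthonormal basis for the span of its columns outside $\partial v$, and let $T_v$ complete it to a basis of the whole column span. Rank-revealing elimination [IMH] and Cholesky factorization do this in time $O(f_vk_v^{\omega-1})$.

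The least-norm solution has the form $\sum_v W_v\xi_v$. Going up the tree, the front rows outside $\partial v$ determine $\xi_v$, and we subtract its contribution from the other front rows. One downward pass evaluates the sum.

Finally, induction on (3) gives $y|_{J_v}\in U_vy_v+L_v^0$, $g_v=U_v^\top g$ and $W_v^\top g=0$. ∎

### Reduction to phases

Normalize $D=1$ and $\|c\|\le1$, and let $\beta=2/\epsilon$. Consider the standard-form program
$$\min\ c^\top\xi+\beta\,\mathbf 1^\top(p+p')\quad\text{s.t.}\quad A(\xi+p-p')=b-Al,\quad \xi+\xi'=u-l,\quad \xi,\xi',p,p'\ge0.$$
Replacing each leaf by four leaves gives a dissection tree for it, with the same costs up to constants.

Let $e$ be the least-norm solution of $Ae=b-A(l+u)/2$. Feasibility gives $\|e\|\le1/2$. Start from $\xi=\xi'=(u-l)/2$, $p=\mathbf 1+e/2$ and $p'=\mathbf 1-e/2$. Use dual multipliers $0$ for the first group of equations and $-2\beta/(u_i-l_i)$ for the second. Every product of a variable and its dual slack then lies in $[3\beta/4,5\beta/4]$.

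Once the duality gap is at most $\epsilon$, we have
$$c^\top(l+\xi)+\beta\|p+p'\|_1\le\mathrm{OPT}+\epsilon.$$
Since $c^\top(l+\xi)\ge \mathrm{OPT}-1$, this gives $\|p+p'\|_1\le\epsilon$, and $x=l+\xi+p-p'$ satisfies (2). So it suffices to run $O(\log(m/\epsilon))$ *phases*, each reducing the gap bound by a constant factor.

From now on $A$, $L$ and $m$ refer to the standard-form program, and $(x,s)$ is a positive feasible pair of variables and slacks. Each phase starts by rescaling coordinates so that $x=s=:z$ and applying Lemma 4. The linear constraints become
$$x\in z+L^\perp,\qquad s\in z+L.$$
We check the output of each phase. If the check fails or the time budget is exceeded, we repeat the phase. Constant success probability therefore suffices.

## 3. Proof of Theorem 1

We maintain $x_is_i\ge t$ for all $i$ and $x^\top s\le4mt$. Scale so that $t=2$, which gives $z\ge\mathbf 1$ and $\|z\|^2\le8m$. We will reach $t=3/4$.

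### A phase in $O(m\log m)$ coordinate updates

Let $R=I-2WW^\top$, which is orthogonal. For any $p\in\mathbb R^m$, the pair
$$x(p)=p+R(p-z),\qquad s(p)=p-R(p-z)$$
satisfies the linear constraints. Its gap is affine in $p$:
$$x(p)^\top s(p)=2z^\top p-\|z\|^2. \tag{4}$$

For $y\in\mathbb R^m$, with functions applied coordinatewise, define
$$G=\sinh y-R(\cosh y-z).$$
Expanding $\|\sinh y-G\|^2=\|\cosh y-z\|^2$ gives
$$2\langle G,\sinh y\rangle=\|G\|^2+2z^\top\cosh y-\|z\|^2-m. \tag{5}$$

**Algorithm.** Let $T=C\log m$ for a large constant $C$, and start at $y=0$. Repeat the following step.

1. Put $\lambda_i=4(\cosh y_i+G_i^2)$. The step has *duration* $\Delta=1/\sum_i\lambda_i$.
2. Choose $i$ with probability $\Delta\lambda_i$, and subtract $G_i/\lambda_i$ from $y_i$.

Stop when the total duration reaches $T$, or after $81mT$ steps. A bar denotes the duration-weighted average of values taken at the starts of steps. Output $x(p),s(p)$ for $p=\frac78\overline{\cosh y}+\frac18z$.

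**Lemma 5.** With probability at least $1/25$, the output is positive, all its products are at least $3/4$, and its gap is at most $3m$.

*Proof.* Let $\Phi=\sum_i\cosh y_i$. Every jump $\delta$ has $|\delta|\le1/8$, so $\cosh(a+\delta)\le\cosh a+\delta\sinh a+\delta^2\cosh a$. By (5), the conditional expected change of $\Phi$ is at most
$$\Delta\big(-\langle G,\sinh y\rangle+\tfrac14\|G\|^2\big)=-\Delta\big(\tfrac14\|G\|^2+z^\top\cosh y\big)+\tfrac{\Delta}{2}(\|z\|^2+m).$$
Let $\Sigma$ be the sum of $\Delta(\frac14\|G\|^2+z^\top\cosh y)$ over all steps. Each summand is at least $1/16$. The total duration is at most $T+1$, so optional stopping gives
$$\mathbb E[\Phi+\Sigma]\le m+\tfrac12(T+1)(\|z\|^2+m).$$
Since $\|z\|^2\le 8m$, Markov's inequality shows that with probability at least $1/20$,
$$\Phi+\Sigma\le\tfrac12T(\|z\|^2+2m)\le5mT.$$
On this event:

- there are at most $80mT$ steps, so the duration reaches $T$;
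- $2z^\top\overline{\cosh y}-\|z\|^2\le2m$;
- the final $y$ has $\|y\|_\infty\le\ln(10mT)\le T/16$.

For each $i$, the process $y_i+\sum\Delta G_i$ is a martingale. Its increments have size at most $1/4$. Its conditional variances sum to at most $\sum\Delta G_i^2/\lambda_i\le(T+1)/4$. By Freedman's inequality [Fr], its final value exceeds $T/16$ in size with probability $e^{-\Omega(T)}$. So, after discarding a further event of probability $1/100$, we have $\|\overline G\|_\infty\le1/8$.

Now $x(\overline{\cosh y})=\overline{e^y}-\overline G$, $s(\overline{\cosh y})=\overline{e^{-y}}+\overline G$, and $x(z)=s(z)=z\ge\mathbf 1$. Therefore
$$x(p)\ge\tfrac78\overline{e^y},\qquad s(p)\ge\tfrac78\overline{e^{-y}}.$$
By Cauchy–Schwarz, every product is at least $49/64>3/4$. By (4), the gap is at most $\frac78\cdot2m+\frac18\cdot8m<3m$. ∎

### Implementation

Compute each $W_v$ explicitly by pushing $K_v$ down through the matrices $T_u$ of the descendants $u$ of $v$. One pair $(u,v)$ costs $O(f_{\max}k_u^{\omega-1})$, and each $u$ has at most $h$ ancestors. This is within the bound of Theorem 1. It remains to perform a step in time $\tilde O(f_{\max})$.

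Write $G=\chi+W\xi$, where $\chi=z-e^{-y}$ and $\xi=2W^\top(\cosh y-z)$. Each row of $W$ has $\tilde O(f_{\max})$ nonzeros. A step changes one entry of $\chi$ and the blocks $\xi_v$ on one root-to-leaf path. In time $\tilde O(f_{\max})$ we can thus evaluate any $G_i$ and maintain $\xi$, $W^\top\chi$ and
$$\|G\|^2=\|\chi\|^2+2\langle W^\top\chi,\xi\rangle+\|\xi\|^2.$$
Time stamps maintain $\overline{\cosh y}$, and a tree of partial sums samples proportionally to $\cosh y_i$. We still need to sample proportionally to $G_i^2$.

Draw a normalized Gaussian sketch $\Gamma$ with $O(h^2\log m)$ rows. For a node $u$,
$$\Gamma(G|_{J_u})=\Big[\Gamma(\chi|_{J_u})+\sum_{v\text{ in the subtree of }u}\Gamma W_v\xi_v\Big]+\sum_{v\text{ above }u}\Gamma(W_v|_{J_u})\,\xi_v.$$
Precompute the matrices $\Gamma(W_v|_{J_u})$ for all $u$ in the subtree of $v$. Done bottom-up, this takes total time $\tilde O(mf_{\max})$. Store the bracket at $u$; a step changes it only on one path. Updates and queries then take time $\tilde O(f_{\max})$.

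To sample, descend from the root, choosing children proportionally to their squared sketched norms. Let $\pi_i$ be the probability of reaching leaf $i$. Accept it with probability $\min(1,G_i^2/(2\pi_i\|G\|^2))$, and otherwise retry.

If all squared sketched norms are accurate to $1\pm1/(10h)$, then $\pi_i\ge G_i^2/(2\|G\|^2)$. Each trial then succeeds with probability $1/2$, and the output has exactly the required law.

We may therefore couple the implementation with an ideal run that is independent of $\Gamma$, until the sketch is first inaccurate on that run. Gaussian concentration and a union bound over its steps and nodes make this event have probability at most $1/100$.

The $O(m\log m)$ steps cost $\tilde O(mf_{\max})$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

### 4.1 Setup

Put $\hat k_v=\max_u k_u2^{-\operatorname{dist}(u,v)}$. Adjacent values differ by a factor of at most 2. There are $O(2^j)$ nodes at distance $j$ from any node, so
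$$\nu:=\sum_v\hat k_v^\theta=O\Big(\sum_vk_v^\theta\Big).$$
Let $w_v=\hat k_v^{(\theta-1)/2}\ge1$, so that $\sum_v d_vw_v^2\le\nu$. Note that $\nu\ge m$ and $\log\nu=O(h)$.

We maintain the invariant $x_is_i\ge x^\top s/(4\nu)$. Scale so that $\|z\|^2=4\nu$, which gives $z\ge\mathbf 1$. In time $\tilde O(\nu)$ we will find a positive feasible pair with gap at most $2\nu$ and all products at least $1/2$. By Section 2 this proves the theorem.

Let $\Lambda=C_0h$ for a large integer constant $C_0$. Constants in error estimates do not depend on $C_0$. Set
$$\gamma=\Lambda^{-4},\qquad\eta=\Lambda^{-5},\qquad\iota=\Lambda^{-6},\qquad\zeta=\Lambda^{-7},\qquad\delta=\Lambda^{-16}.$$
Let $\mu_0$ be the largest power of two that is at most $1/(2\sqrt\nu)$. The phase has *epochs* $\mu=\mu_0,2\mu_0,\dots,1/2$. In epoch $\mu$, put $r_v=\mu w_v$.

Write $\operatorname{sym}X=(X+X^\top)/2$ and $\mathcal L_B(H)=BH+HB$. If $B\succ0$ has condition number $\kappa$ and $Z=\mathcal L_B(H)$, then in either the spectral or the Frobenius norm,
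$$\|H\|\le\frac{\|Z\|}{2\lambda_{\min}(B)},\qquad \|HB\|,\ \|BH\|\le(2+\ln\kappa)\|Z\|. \tag{6}$$
This follows from $H=\int_0^\infty e^{-tB}Ze^{-tB}dt$ and $\|Be^{-tB}\|\le\min(\|B\|,1/t)$.

### 4.2 States and residuals

A *state* $S$ assigns to each node a tuple $S_v$ consisting of:

- vectors $y_v,g_v\in\mathbb R^{d_v}$;
- an invertible $d_v\times d_v$ matrix $F_v$;
- a symmetric $d_v\times d_v$ matrix $B_v$;
- a scalar $j_v$.

Nodes with $d_v=0$ carry no data. At a leaf $i$ we put $s_i=z_i+y_i$ and $x_i=z_i+g_i$, and require $x_i,s_i,F_i>0$.

Informally, $F_v^\top F_v$ is a Schur complement, and $B_v$ describes an ellipsoid of errors that the subtree can absorb. Each node inherits its parent's ellipsoid and enlarges it by a ball of radius $j_v$. Large nodes get large radii, so they tolerate stale data.

At an internal node $v$, let $P$ be the orthogonal projector onto $\operatorname{range}(F_*K_v)$. Define
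$$M=(I-P)F_*T_vF_v^{-1},\qquad E=I-M^\top M,\qquad Q=M(I+E/2).$$
For a child $c$, let $Q_c$ be the corresponding block row of $Q$, and put
$$N_c=[\,Q_cB_v\ \ \ j_cI\,],\qquad \hat B_c=(N_cN_c^\top)^{1/2}.$$

Let $F=\operatorname{diag}(F_v,F_*)$, and let $\Pi$ be the orthogonal projector onto $\mathcal G=\{(\xi,M\xi+P\xi')\}$. Condition (3) at $v$ says exactly that $F(y_v,y_*)\in\mathcal G$ and $F^{-\top}(-g_v,g_*)\in\mathcal G^\perp$. The *residuals defined at $v$* are
$$(\rho_v^\uparrow,\rho_*^\downarrow)=2(I-\Pi)F(y_v,y_*)-2\Pi F^{-\top}(-g_v,g_*),$$
$$R_v^\uparrow=\operatorname{sym}(EB_v),\qquad R_c^\downarrow=2(B_c-\hat B_c).$$
The residuals defined at a leaf $i$ are
$$\rho_i^\uparrow=2(\sqrt{x_is_i}-B_i),\qquad R_i^\uparrow=B_i\big(2\ln F_i-(1-\gamma)\ln(x_i/s_i)\big).$$
Also put $\phi_i=\frac12\ln(x_i/s_i)-\ln F_i$.

A state is *good* if $j_v\ge\frac34r_v$, $\sum_v d_vj_v^2\le10\nu$, $|\phi_i|\le1$, and every residual with subscript $v$ has norm at most $4\zeta r_v$.

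**Lemma 6.** In a good state:

(a) $B_v\succeq\frac12r_vI$, $\|B_v\|=O(\sqrt\nu)$, and $\sum_{\text{leaves}}B_i^2\le(1+O(\iota))\sum_vd_vj_v^2$.

(b) At each internal node, $\|E\|=O(\zeta)$ and $\|EB_v\|=O(\iota r_v)$. With $M'=M(I-E)^{-1}$, both $\|B_c^{-1}M_cB_v\|$ and $\|B_c^{-1}M'_cB_v\|$ are at most $1+O(\iota)$.

(c) In time $O(\nu)$ one can compute an exactly feasible pair $(x',s')$ within coordinatewise factors $1\pm O(\iota)$ of $(x,s)$.

(d) $|\phi_i|=O(\Lambda^{-3})$.

*Proof.* We have $\hat B_c\succeq j_cI$ and $\|B_c-\hat B_c\|\le2\zeta r_c$. Hence $B_c\succeq\frac12r_cI$ and $B_c=\hat B_c(I+O(\zeta))$. By (6), $\|E\|=O(\zeta)$, so $\|Q\|\le1+O(\zeta)$. Thus
$$\sum_c\|B_c\|_F^2\le(1+O(\zeta))\Big(\|B_v\|_F^2+\sum_cd_cj_c^2\Big).$$
Induction on depth gives (a).

The condition number of $B_v$ is therefore $O(\nu)$. By (6), $\|EB_v\|=O(\iota r_v)$, so $\|B_v^{-1}EB_v\|=O(\iota)$. Since $\|\hat B_c^{-1}Q_cB_v\|\le1$ and $M=Q(I+E/2)^{-1}$, (b) follows.

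For (c), note that the two terms defining $(\rho_v^\uparrow,\rho_*^\downarrow)$ are orthogonal. So adding some $(e_v,e_*)$ of norm $O(\zeta r_v)$ moves $F(y_v,y_*)$ into $\mathcal G$. Define corrections top-down by
$$\xi_*=e_*+M(\xi_v-e_v).$$
Then the vectors $y_v+F_v^{-1}\xi_v$ satisfy the first condition of (3). By (b),
$$\|B_c^{-1}\xi_c\|\le(1+O(\iota))\|B_v^{-1}\xi_v\|+O(\zeta).$$
So $|\xi_i|=O(\iota B_i)$ at leaves. Since $F_is_i=e^{-\phi_i}\sqrt{x_is_i}=\Theta(B_i)$, the relative change in $s_i$ is $O(\iota)$. The argument for $g$ is the same, using $(-\xi,M'\xi)\in\mathcal G^\perp$. Lemma 4 gives feasibility.

For (d), the relation $(x'-z)^\top(s'-z)=0$ gives $z^\top(x'+s')=x'^\top s'+\|z\|^2=O(\nu)$. So $x_i,s_i=O(\nu)$, while $x_is_i=\Omega(1/\nu)$. Hence $|\ln(x_i/s_i)|=O(h)$. Now use $2\phi_i=\gamma\ln(x_i/s_i)-R_i^\uparrow/B_i$. ∎

### 4.3 Derivatives

For a tangent vector $\dot S$, write $\Delta_v=2\dot F_vF_v^{-1}$. Let $q$ denote the spectral or the Frobenius norm. Omitting the subscript $v$ on the right, define
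$$|\dot S_v|_q=\|F\dot y\|+\|F^{-\top}\dot g\|+\|\Delta B\|_q+\|B\Delta\|_q+\|\dot B\|_q+\|\dot jI\|_q.$$
The four *waves* at $v$ are
$$a^\uparrow=F\dot y+F^{-\top}\dot g,\qquad a^\downarrow=F\dot y-F^{-\top}\dot g,\qquad X^\uparrow=\operatorname{sym}(\Delta B),\qquad X^\downarrow=2\dot B.$$

**Lemma 7.** At a good state, let $\sigma$ be the sum of $|\dot S_u|_q$ over $v$ and its children. Every residual defined at $v$ has derivative $O(\Lambda\sigma)$ in the norm $q$.

*Proof.* Note that $\|\Delta_u\|_q=O(\sigma/r_v)$ for these nodes $u$.

Let $v$ be internal. From $2\dot P=(I-P)\Delta_*P+P\Delta_*^\top(I-P)$ and $PM=0$ we obtain
$$2\dot M=(I-P)\Delta_*M-P\Delta_*^\top M-M\Delta_v,\qquad \dot E=\operatorname{sym}\big((I-E)\Delta_v-M^\top\Delta_*M\big). \tag{7}$$
By Lemma 6(b), $MB_v$ equals $B_*$ times a matrix of bounded norm. Hence $\dot MB_v$, $\dot EB_v$, $\dot QB_v$, $\dot N_c$ and $\dot R_v^\uparrow$ are all $O(\sigma)$.

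Put $Z=\dot N_cN_c^\top\hat B_c^{-1}$, which is $O(\sigma)$. Differentiating $\hat B_c^2=N_cN_c^\top$ gives $\dot{\hat B}_c=2\operatorname{sym}(\mathcal L_{\hat B_c}^{-1}(Z)\hat B_c)$. This is $O(\Lambda\sigma)$ by (6).

For the vector residuals, let $\Delta=\operatorname{diag}(\Delta_v,\Delta_*)$. As in (7), the motion of $F$ changes $(I-\Pi)F(y_v,y_*)$ at a rate equal to $\frac12((I-\Pi)\Delta-\Pi\Delta^\top)$ times that same vector. This is $O(\zeta\sigma)$. The other term is symmetric under $F\mapsto F^{-\top}$ and $\Pi\mapsto I-\Pi$. Therefore
$$(\dot\rho_v^\uparrow,\dot\rho_*^\downarrow)=(a_v^\uparrow,a_*^\downarrow)-(2\Pi-I)(a_v^\downarrow,a_*^\uparrow)+O(\zeta\sigma). \tag{8}$$

At a leaf, direct differentiation gives
$$\dot\rho^\uparrow=a^\uparrow\cosh\phi+a^\downarrow\sinh\phi-X^\downarrow,$$
$$\dot R^\uparrow=X^\uparrow+\frac{(1-\gamma)B}{\sqrt{xs}}(a^\downarrow\cosh\phi+a^\uparrow\sinh\phi)+\frac{R^\uparrow}{2B}X^\downarrow.$$
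By Lemma 6(d), these become
$$\dot\rho^\uparrow=a^\uparrow-X^\downarrow+\phi a^\downarrow+O(\iota\sigma),\qquad \dot R^\uparrow=X^\uparrow+(1-\gamma)a^\downarrow+\phi a^\uparrow+O(\iota\sigma). \tag{9}$$
All the required bounds follow. ∎

### 4.4 A local flow that dissipates the residuals

Vector waves carry the Euclidean norm. For a symmetric matrix $X$, define
$$\|X\|_\uparrow=\|\Delta B\|_F,\quad\text{where }\Delta=\Delta^\top\text{ and }\operatorname{sym}(\Delta B)=X,$$
$$\|X\|_\downarrow=\min\{\|Z\|_F:\operatorname{sym}(ZB)=\operatorname{sym}(XB)\}.$$
In an eigenbasis of $B$ with eigenvalues $\beta_a$, their squares are $\sum\kappa_{ab}X_{ab}^2$ and $\sum\kappa_{ab}^{-1}X_{ab}^2$, where
$$\kappa_{ab}=\frac{2(\beta_a^2+\beta_b^2)}{(\beta_a+\beta_b)^2}\in[1,2].$$
So they are dual Hilbert norms, both equivalent to the Frobenius norm.

If $\|B'-B\|\le\varepsilon\lambda_{\min}(B)$, then $\|\Delta(B'-B)\|_F\le\varepsilon\|\Delta B\|_F$. Replacing $B$ by $B'$ therefore changes $\|\cdot\|_\uparrow$, and by duality $\|\cdot\|_\downarrow$, by a factor $1\pm O(\varepsilon)$.

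A node $v$ of depth $h_v$ has four *channels*:

| Residual | Wave | Norm | Weight $\pi$ |
|---|---|---|---|
| $\rho_v^\uparrow$ | $a_v^\uparrow$ | Euclidean | $1+\eta h_v$ |
| $\rho_v^\downarrow$ | $a_v^\downarrow$ | Euclidean | $1-\eta h_v$ |
| $R_v^\uparrow$ | $X_v^\uparrow$ | $\uparrow$ | $1+\gamma/2+\eta h_v$ |
| $R_v^\downarrow$ | $X_v^\downarrow$ | $\downarrow$ | $1+\gamma/2-\eta h_v$ |

For a residual $R$ with subscript $v$, treating vectors as one-column matrices, put
$$\psi(R)=\frac{(\zeta r_v)^2}{2\Lambda}\operatorname{tr}\Big[\Big(\frac{R^\top R}{(\zeta r_v)^2}\Big)^{\Lambda}\Big],\qquad \Psi=\sum_{\text{channels}}\pi\,\psi(R).$$

The rates $\dot j_v$ will be prescribed. Given them, the *ideal velocity* $V$ is the tangent vector with symmetric $\Delta_v$ in which each wave is minus the gradient of $\psi$ at its residual, taken in its channel's norm. With $\nabla$ the Frobenius gradient, this reads
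$$a^{\uparrow}=-\nabla\psi(\rho^{\uparrow}),\quad a^{\downarrow}=-\nabla\psi(\rho^{\downarrow}),\quad \Delta=-\mathcal L_{B^2}^{-1}\mathcal L_B\nabla\psi(R^\uparrow),\quad \dot B=-\mathcal L_{B^2}\mathcal L_B^{-2}\nabla\psi(R^\downarrow). \tag{10}$$
Thus $V_v$ depends only on $v$, its children, its parent and its sibling.

**Lemma 8.** At a good state, the derivative of $\Psi$ along $V$ is at most
$$-\Omega(\eta)\sum_v|V_v|_F^2+O\Big(\sum_vd_v\dot j_v^2\Big).$$

*Proof.* The *outputs* of $v$ are its up channels and its children's down channels. Its *inputs* are its down channels and its children's up channels. Every channel is an output of one node and an input of one node.

Write $\chi$ for a wave. In this proof, waves are measured in their channel norms. With $\sigma$ as in Lemma 7 for the Frobenius norm, we show that at every node
$$2\sum_{\rm out}\pi\dot\psi\le\sum_{\rm in}(\pi-\eta)\|\chi\|^2-\sum_{\rm out}\pi\|\chi\|^2+\mathcal E,\qquad \mathcal E=O\Big(\iota\sigma^2+\sum_cd_c\dot j_c^2\Big). \tag{11}$$
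Up to constants, $|V_v|_F^2$ equals $d_v\dot j_v^2$ plus the four squared wave norms. Since $\iota\ll\eta$, summing (11) over nodes proves the lemma.

*Internal nodes.* We will write the derivative of each output residual as $\chi-\hat\chi+O(\iota\sigma)$. Since $\chi$ is minus the gradient, this gives
$$2\dot\psi\le\|\hat\chi\|^2-\|\chi\|^2+O(\iota\sigma^2).$$
It then suffices to prove, separately for the vector and the matrix channels,
$$\|\hat\chi_v^\uparrow\|^2\le\|\chi_*^\uparrow\|^2+\mathcal E,\qquad \|\hat\chi_v^\uparrow\|^2+\|\hat\chi_*^\downarrow\|^2\le\|\chi_*^\uparrow\|^2+\|\chi_v^\downarrow\|^2+\mathcal E. \tag{12}$$
Indeed, multiply these by $\pi_v^\uparrow-\pi_c^\downarrow\ge0$ and $\pi_c^\downarrow$ respectively, and add. Since $\pi_v^\uparrow=\pi_c^\uparrow-\eta$ and $\pi_c^\downarrow=\pi_v^\downarrow-\eta$, this yields (11).

For vectors, (12) follows from (8). The matrix $2\Pi-I$ is orthogonal, and its $(v,v)$ block is $2(I+M^\top M)^{-1}-I=O(\zeta)$.

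For matrices, put $\Gamma=\Delta_*MB_v$. Lemma 6(b) gives
$$\|\Gamma\|_F^2\le\sum_c\|X_c^\uparrow\|_\uparrow^2+O(\iota\sigma^2). \tag{13}$$
By (7), $\dot EB_v=\Delta_vB_v-M^\top\Gamma+O(\iota\sigma)$. So we may take $\hat X_v^\uparrow=\operatorname{sym}(M^\top\Delta_*MB_v)$, whose norm is $\|M^\top\Gamma\|_F$. This proves the first inequality in (12).

Choose $Z$ attaining $\|X_v^\downarrow\|_\downarrow$, and put $Y=QZ+2\dot QB_v$. Let $\tilde M=M(M^\top M)^{-1/2}$. It is an isometry within $O(\zeta)$ of $M$ and $Q$. When (7) is substituted into $2\dot QB_v$, the terms $M\Delta_vB_v$ cancel, leaving
$$Y=\tilde MZ+(I-2P-\tilde M\tilde M^\top)\Gamma+O(\iota\sigma).$$
The matrix in parentheses vanishes on the range of $\tilde M$ and is orthogonal on its complement. Hence
$$\|Y\|_F^2=\|Z\|_F^2+\|\Gamma\|_F^2-\|M^\top\Gamma\|_F^2+O(\iota\sigma^2). \tag{14}$$

Take $\hat X_c^\downarrow=2\dot{\hat B}_c$. Differentiating $\hat B_c^2=Q_cB_v^2Q_c^\top+j_c^2I$ gives
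$$\operatorname{sym}(\hat X_c^\downarrow\hat B_c)=\operatorname{sym}\big([\,Y_c\ \ \ 2\dot j_cI\,]N_c^\top\big).$$
The matrix $N_c^\top\hat B_c^{-1}$ is an isometry. So, in the down norm of $\hat B_c$,
$$\|\hat X_c^\downarrow\|_\downarrow^2\le\|Y_c\|_F^2+4d_c\dot j_c^2.$$
Passing from $\hat B_c$ to $B_c$ costs a factor $1+O(\zeta)$. With (13) and (14), this proves the second inequality in (12).

*Leaves.* Let $\pi=1+\eta h_i$ and $\pi'=\pi+\gamma/2$ be the output weights, and put $e=X^\uparrow+(1-\gamma)a^\downarrow$. By (9) and $\gamma|\phi|=O(\iota)$, the left side of (11) equals
$$\pi\big[(X^\downarrow)^2-(a^\uparrow)^2-(a^\uparrow-X^\downarrow)^2\big]+\pi'\big[(1-\gamma)^2(a^\downarrow)^2-(X^\uparrow)^2-e^2\big]-2\phi a^\uparrow e+O(\iota\sigma^2).$$
Here $-\pi'e^2-2\phi a^\uparrow e\le\phi^2(a^\uparrow)^2=O(\iota\sigma^2)$. Since $(2h+1)\eta\le\gamma/2$, we also have
$$\pi\le(1+\gamma/2-\eta h_i)-\eta,\qquad \pi'(1-\gamma)^2\le1-\gamma\le(1-\eta h_i)-\eta.$$
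This proves (11). ∎

### 4.5 Computing the velocity from stale data

We use standard rational approximations, namely the alternating-direction identity and Newman's construction [N]. Let $q_1,q_2,\dots$ list every power of two in $[2^{-\Lambda},2^\Lambda]$ exactly $\Lambda$ times. Put $C_l(a)=\prod_{i\le l}\frac{q_i-a}{q_i+a}$, and let $C$ be the full product. In a good state, $|C|\le3^{-\Lambda}$ on the spectra of $B$, $B^2$ and $\hat B$. Telescoping gives
$$\frac{1-C(a)C(b)}{a+b}=\sum_l2q_l\,\frac{C_{l-1}(a)}{q_l+a}\,\frac{C_{l-1}(b)}{q_l+b}. \tag{15}$$
This approximates $\mathcal L_B^{-1}(Z)$, to relative error $3^{-\Lambda}$, by $O(\Lambda^2)$ terms of the form $g(B)Zg(B)$ with $g$ rational.

Also, $a\frac{1-C(a)}{1+C(a)}$ is even in $a$. It is thus a rational function of $a^2$ of degree $O(\Lambda^2)$, and it approximates the square root to relative error $O(3^{-\Lambda})$.

The algorithm keeps a stale copy $\bar S$ of $S$. Call it *close* if $|S_v-\bar S_v|_{\rm op}\le\delta r_v$ for all $v$, measured at $S$. Let $\bar V$ be the velocity (10) evaluated at $\bar S$ with these approximations.

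**Lemma 9.** Let $S$ be good, with residuals at most $3\zeta r_v$, $j_v\ge r_v$ and $\sum d_vj_v^2\le5\nu$. Let $\bar S$ be close. Then $\bar S$ is good, the tangent norms at $S$ and $\bar S$ agree up to $1\pm O(\delta)$, and
$$|\bar V_v-V_v|_F=O(\Lambda^{-7})\,(|V_v|_F+r_v).$$

*Proof.* Write $\bar F=(I-H)F$. Then $\|HB\|,\|BH\|=O(\delta r_v)$ and $\|H\|=O(\delta)$. Hence $(I-H)^{-1}\bar B=B(I+O(\delta))$ and $\bar B=(I+O(\delta))B$. This compares the tangent norms, and the same holds along the segment from $S$ to $\bar S$.

On that segment, the leaf values $x_i,s_i,F_i$ and all $j_v$ change by factors $1\pm O(\delta)$. While the segment is good, Lemma 7 bounds the change of each residual by $O(\Lambda\delta r_v)\ll\zeta r_v$. By continuity and Lemma 6(d), the whole segment is good.

Let $R$ and $\bar R$ be an exact residual and its computed stale value, both divided by $\zeta r_v$. Then $\|R-\bar R\|=O(\Lambda^{-8})$. Put $p=2\Lambda-1$. Since $d_v^{1/(2p)}\le 2$, the same bound holds in the Schatten $2p$-norm.

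The matrix $g(R)=R(R^\top R)^{\Lambda-1}$ is a product of $p$ factors, and $\|g(R)\|_F=\|R\|_{2p}^p$. Telescoping and Hölder's inequality give
$$\|g(R)-g(\bar R)\|_F\le O(p\Lambda^{-8})\big(\|R\|_{2p}+O(\Lambda^{-8})\big)^{p-1}=O(\Lambda^{-7})(\|g(R)\|_F+1).$$
The gradient of $\psi$ is $\zeta r_vg(R)$, and the channel norms change by factors $1\pm O(\delta)$. So the waves obey the claimed bound.

Converting waves into velocities with $\bar F,\bar B$ in place of $F,B$ adds relative error $O(\delta)$. For the frame, $\bar\Delta$ is seen at $S$ as $\bar\Delta(I-H)$, and the matrices $\bar\Delta HB$, $B\bar\Delta H$ and $\bar\Delta(B-\bar B)$ all have Frobenius norm $O(\delta\|\bar\Delta B\|_F)$. For the vectors it follows from $\|H\|=O(\delta)$. ∎

**Lemma 10.** Suppose the matrices $\bar F_v,\bar B_v,\bar j_vI$ change by factored updates of rank at most $k$, where $1\le k\le \hat k_v$, and $\bar y_v,\bar g_v$ change arbitrarily. Then $\bar V$ and its norms at $\bar S$ can be updated in time $\tilde O(\hat k_v^2k^{\theta-2})$.

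*Proof.* Only $O(1)$ nearby nodes are affected. By (10) and (15), their matrix velocities are expression trees of size $\Lambda^{O(1)}$. These use sums, products, transposes and inverses of matrices of order $O(\hat k_v)$. All the inverses exist at good states.

Store the value of every subexpression, and propagate factored changes using
$$X'Y'-XY=(X'-X)Y'+X(Y'-Y)$$
and the Woodbury identity. Ranks add at sums and products and are preserved at inverses, so they stay $\tilde O(k)$. Each update is then a constant number of thin products, each costing $\tilde O(\hat k_v^2k^{\theta-2})$.

Maintain $\Pi$ and the matrices in the definition of $|\cdot|_F$ in the same way. Vectors and norms are recomputed in time $\tilde O(\hat k_v^2)$. ∎

### 4.6 Keeping the copy close

Put $e_v=\delta r_v/\Lambda^3$. The state moves with velocity $\bar V$. Node $v$ *ticks* each time $\int|\bar V_v|_F\,dt$, measured at $\bar S$, has grown by $e_v$. The copy $\bar S_v$ changes only at ticks of $v$.

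Velocities are thus piecewise constant. A priority queue finds the next tick. We advance $S_v$ explicitly, at cost $O(d_v^2)$, only when $v$ ticks or its velocity changes.

We need a way to remove the large singular values of a matrix. Suppose $\|Z\|_F^2\le ke^2$. Let $\Omega$ be a normalized Gaussian matrix with $O(k+\Lambda)$ columns. Put $Y=Z\Omega$ and
$$Z'=e^2(YY^\top+e^2I)^{-1}Z=Z-Y(Y^\top Y+e^2I)^{-1}Y^\top Z.$$
Then $Z-Z'$ has rank $O(k+\Lambda)$, and with probability $1-2^{-\Lambda}$,
$$\|Z'\|_F\le\|Z\|_F,\qquad\|Z'\|\le\sqrt2\,e. \tag{16}$$
To see this, put $Z_0=(ZZ^\top+e^2I)^{-1/2}Z$, so that $\|Z_0\|\le1$ and $\|Z_0\|_F^2\le k$. For any such matrix, the stable-rank product theorem [CNW] gives $\|Z_0\Omega\Omega^\top Z_0^\top-Z_0Z_0^\top\|\le1/2$ with the stated probability. Hence $ZZ^\top\preceq2(YY^\top+e^2I)$, which gives (16).

**Lemma 11.** While the hypotheses of Lemma 9 hold, we can maintain $|S_v-\bar S_v|_{\rm op}\le\delta r_v/2$ at amortized cost $\tilde O(\hat k_v^{\theta-1/2})$ per tick. The failure probability per tick is $O(2^{-\Lambda})$.

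*Proof.* Drop the subscript $v$. Refresh $\bar y,\bar g$ at every tick. Let $t_0$ be the least power of two with $t_0^2\ge d$. Every $t_0$ ticks, reset $\bar S_v=S_v$ and restart the tick count. Between ticks $j$ moves by at most $e/\sqrt d$, so $|j-\bar j|\le2e$ always.

The remaining discrepancies are
$$B-\bar B\qquad\text{and}\qquad\mathcal L_B(H),\quad H=I-\bar FF^{-1}.$$
Between ticks, $\dot H=\frac12(I-H)\Delta$. Since $\|BH\|=O(\delta r)$, each discrepancy moves by $O(e)$ in Frobenius norm from one tick to the next.

Treat each discrepancy $\mathcal D$ as follows. At tick $t<t_0$, let $2^\ell$ be the largest power of two dividing $t$. Let $Z$ be the current $\mathcal D$ minus its value just after tick $t-2^\ell$. Apply (16) with $k=O(4^\ell)$, and subtract $Z-Z'$ from $\mathcal D$:

- for $B-\bar B$, add $\operatorname{sym}(Z-Z')$ to $\bar B$;
- for $\mathcal L_B(H)$, add $\mathcal L_B^{-1}(Z-Z')F$ to $\bar F$.

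Symmetrizing preserves (16). Call what remains of $Z$ a *piece of level $\ell$*. We carry out these operations with Frobenius error at most $e$, as explained below.

The matrix $Z$ is the sum of one piece of each lower level and the latest movement. By induction, a piece of level $\ell$ has Frobenius norm $O(2^\ell e)$, which justifies the choice of $k$. By (16), it has spectral norm $O(e)$.

At any time $\mathcal D$ is a sum of $O(\Lambda)$ pieces and the latest movement. So $\|\mathcal D\|=O(\Lambda e)$. By (6), $|S_v-\bar S_v|_{\rm op}=O(\Lambda^2e)\le\delta r/2$.

It remains to bound the cost. We access $Z$ only through products with thin matrices, keeping $O(\Lambda)$ snapshots of $F,\bar F^{-1},B,\bar B$. We apply $\bar FF^{-1}=(F\bar F^{-1})^{-1}$ by a Neumann series. We apply $\mathcal L_B^{-1}$ by (15), which multiplies rank by $O(\Lambda^2)$. Each $(B+q_lI)^{-1}$ is applied by a Neumann series around the maintained $(\bar B+q_lI)^{-1}$.

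These series have ratio $O(\delta)$, so $O(\Lambda)$ terms give relative error $2^{-\Lambda}$. This is enough, because $e$ and the eigenvalues of $B$ lie between $(\Lambda\nu)^{-O(1)}$ and $(\Lambda\nu)^{O(1)}$.

Including Lemma 10, a tick of level $\ell$ costs $\tilde O(\hat k^2\,4^{\ell(\theta-2)})$. A reset obeys the same bound with $2^\ell=t_0$. Level $\ell$ occurs at most once per $2^\ell$ ticks. Since $\theta\ge5/2$, the amortized cost is
$$\tilde O\Big(\hat k^2\sum_{2^\ell\le t_0}2^{\ell(2\theta-5)}\Big)=\tilde O(\hat k^{\theta-1/2}).\qquad∎$$

### 4.7 The phase

**Initial state.** Set $y_v=g_v=0$ and $F_v=I$, so that $E=0$ everywhere. Set $j_v=\mu_0w_v$, and compute $B_c=\hat B_c$ top-down with the approximate square root.

At each leaf this gives $\hat B_i^2\le2\mu_0^2\nu\le z_i^2$. Increase $j_i$ until $\hat B_i=z_i$, and set $B_i=z_i$. Now $\sum d_vj_v^2\le5\nu$, and all residuals are at most $\zeta r_v$. So the state is good and $\Psi=O(\mu_0^2\nu)$.

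**Prescribed motion.** Let each $j_v$ be affine in a parameter $t\in[\mu_0,1]$, running from its initial value to $w_v$. Then $j_v\ge tw_v$ and $\sum d_vj_v^2\le5\nu$ throughout.

Epoch $\mu$ lasts one unit of time and moves $t$ uniformly from $\mu$ to $2\mu$. Thus $\sum d_v\dot j_v^2=O(\mu^2\nu)$. At the start of an epoch we set $\bar S=S$ and rebuild all stored values in time $\tilde O(\nu)$. Doubling $\mu$ does not increase $\Psi$.

**Correctness.** Suppose the hypotheses of Lemma 9 hold up to some time. By Lemmas 7 and 9, using $\bar V$ instead of $V$ changes $\dot\Psi$ by $O(\iota)\sum_v(|V_v|_F^2+r_v^2)$. Since $\sum r_v^2\le\mu^2\nu$, Lemma 8 gives
$$\dot\Psi\le-\Omega(\eta)\sum_v|V_v|_F^2+O(\mu^2\nu).$$
The values $\mu^2$ grow geometrically. So in epoch $\mu$,
$$\Psi=O(\mu^2\nu),\qquad\int\sum_v|\bar V_v|_F^2\,dt=O(\mu^2\nu/\eta). \tag{17}$$
The first bound gives, for every residual,
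$$\big(\|R\|/(\zeta r_v)\big)^{2\Lambda}=O(\Lambda\nu/\zeta^2)\le2^{2\Lambda}.$$
Residuals are therefore at most $2\zeta r_v$. Lemmas 6(d) and 11 give the conditions on $\phi_i$ and on closeness with room to spare, and closeness keeps $F_v$ invertible and the leaf values positive. The second bound in (17) limits the number of ticks. By continuity, the hypotheses of Lemma 9 hold throughout the phase.

**Running time.** Let $\ell_v=\int|\bar V_v|_F\,dt$ over one epoch. By (17), $\sum_v\ell_v^2=\tilde O(\mu^2\nu)$. Node $v$ ticks $\tilde O(\ell_v/(\mu w_v))$ times. By Lemma 11 and Cauchy–Schwarz, all ticks together cost
$$\tilde O\Big(\sum_v\frac{\ell_v}{\mu w_v}\hat k_v^{\theta-1/2}\Big)=\tilde O\Big(\frac1\mu\sum_v\ell_v\hat k_v^{\theta/2}\Big)=\tilde O\Big(\frac1\mu\sqrt{\mu^2\nu}\,\sqrt\nu\Big)=\tilde O(\nu).$$
There are $O(h)$ epochs. For large $C_0$, a union bound over ticks makes the failure probability less than $1/2$.

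**Output.** At the end $j_v=w_v$. Lemma 6(a) gives $\sum_iB_i^2\le(1+O(\iota))\nu$, and each $B_i\ge1-O(\zeta)$. Lemma 6(c) returns a positive feasible pair with gap at most $2\nu$ and all products at least $1/2$. This proves Theorem 2. ∎

## 5. Proof of Corollary 3

**(a)** Attach each column as a leaf to a bag containing its support. Duplicate bags so that all degrees are at most three. Recursively cut an edge that splits the columns in a constant ratio.

This gives a dissection tree of height $O(\log m)$. Each piece meets $O(\log m)$ cut edges, and at most $\tau+1$ rows cross each of them. So $f_{\max}=\tilde O(\tau)$ and
$$\sum_vk_v^{\omega-1}\le f_{\max}^{\omega-2}\sum_vm_v=\tilde O(m\tau^{\omega-2}).$$
Apply Theorem 1.

**(b)** Separability applied to a single column shows that columns have $O(1)$ nonzeros. Split the columns recursively along balanced separators. When only $O(1)$ rows remain, split the columns evenly. The height is $O(\log m)$, and the set $Z_u$ of rows meeting both children of $u$ has size $O(m_u^\alpha)$.

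All but $O(1)$ rows in the front of $v$ lie in $Z_u$ for an ancestor $u$ of $v$, possibly $v$ itself. Charge each such row to the lowest such $u$.

A row of $Z_u$ is charged to $u$ by at most two nodes of any one depth. Indeed, two such nodes below the same child of $u$ would put that row in the set $Z_{u'}$ of a lower common ancestor. Therefore $f_{\max}=\tilde O(m^\alpha)$, and for fixed $p\ge1$,
$$\sum_vf_v^p\le h^{O(1)}\Big(m+\sum_u|Z_u|^p\Big)=\tilde O(m+m^{\alpha p}).$$
Use $p=\omega-1$ in Theorem 1. Use $p=5/2$ in Theorem 2, with any multiplication algorithm of exponent at most $5/2$.

**(c)** Build the tree of (b) for the planar graph, with $\alpha=1/2$. This takes nearly linear time [LT]. Each edge has $k$ flow variables and one slack variable, all between zero and its capacity. Replace its leaf by a balanced tree on these $k+1$ columns.

The old fronts grow by a factor $O(k)$, and the new nodes have $f_v=O(m_v)$. Hence $\sum_vf_v^{5/2}=\tilde O(k^{5/2}m^{5/4})$. Apply Theorem 2. ∎

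## References

- [AY] N. Alon, R. Yuster. Solving linear systems through nested dissection. FOCS 2010.
- [B] J. van den Brand. Unifying matrix data structures: simplifying and speeding up iterative algorithms. SOSA 2021.
- [BLSS] J. van den Brand, Y. T. Lee, A. Sidford, Z. Song. Solving tall dense linear programs in nearly linear time. STOC 2020.
- [CLS] M. B. Cohen, Y. T. Lee, Z. Song. Solving linear programs in the current matrix multiplication time. J. ACM, 2021.
- [CNW] M. B. Cohen, J. Nelson, D. P. Woodruff. Optimal approximate matrix product in terms of stable rank. ICALP 2016.
- [DGLSY] S. Dong, G. Goranci, L. Li, S. Sachdeva, G. Ye. Fast algorithms for separable linear programs. arXiv:2310.16351.
- [DLY] S. Dong, Y. T. Lee, G. Ye. A nearly-linear time algorithm for linear programs with small treewidth. arXiv:2011.05365.
- [Fe] A. Fettweis. Wave digital filters: theory and practice. Proc. IEEE, 1986.
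- [Fr] D. A. Freedman. On tail probabilities for martingales. Ann. Probab., 1975.
- [GS] Y. Gu, Z. Song. A faster small treewidth SDP solver. arXiv:2211.06033.
- [IMH] O. H. Ibarra, S. Moran, R. Hui. A generalization of the fast LUP matrix decomposition algorithm and applications. J. Algorithms, 1982.
- [LRT] R. J. Lipton, D. J. Rose, R. E. Tarjan. Generalized nested dissection. SIAM J. Numer. Anal., 1979.
- [LS] Y. T. Lee, A. Sidford. Path finding methods for linear programming. FOCS 2014.
- [LT] R. J. Lipton, R. E. Tarjan. A separator theorem for planar graphs. SIAM J. Appl. Math., 1979.
- [N] D. J. Newman. Rational approximation to $|x|$. Michigan Math. J., 1964.
- [O] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.
- [S] Z. Song. Solving linear programs in the matrix multiplication time. arXiv:2611.07980.
- [V] P. M. Vaidya. A new algorithm for minimizing convex functions over convex sets. Math. Programming, 1996.
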